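\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\M}{\mathcal M}
\newcommand{\pa}{\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[The K\"ahler-Einstein metric in large genus]{The K\"ahler-Einstein
Metric on the Moduli Space of Riemann Surfaces of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to compute the complete K\"ahler-Einstein metric
on the moduli space $\M_g$ of Riemann surfaces when the genus is large. We show
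that it is a multiple of the Weil-Petersson metric plus one correction term for
each closed geodesic of the surface. All of the corrections come from a single
function of one variable, which does not depend on $g$. Outside a set of
vanishing relative volume, the error tends to zero in all $3g-3$ directions at
once.

The K\"ahler-Einstein metric was constructed by Cheng-Yau \cite{cy} and Mok-Yau
\cite{my}. Yau conjectured that it is equivalent to the Teichm\"uller metric.
Liu, Sun and Yau \cite{lsy1} proved this, and showed that it is also equivalent
to the Ricci metric and to the metric which McMullen \cite{mc} had built from
the lengths of short geodesics. The Bergman and Carath\'eodory metrics were
added to this list in \cite{lsy2} and \cite{yeung}. These theorems determine
the K\"ahler-Einstein metric up to a bounded factor, where the bound depends on
$g$. They do not give its value at any point.

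Much more is known about the Weil-Petersson metric. For fixed $g$ it has a full
expansion at the boundary \cite{mezh}. On the universal Teichm\"uller space it
is itself K\"ahler-Einstein, by a theorem of Takhtajan and Teo \cite{tt} which
goes back to a computation of Bowick and Rajeev \cite{br}. Curvature bounds
which are uniform in $g$ were proved in \cite{teo} and \cite{bw}. Mirzakhani
\cite{mi2} showed that a typical surface of large genus looks like the
hyperbolic plane near most of its points, so one might expect the
Weil-Petersson and K\"ahler-Einstein metrics to become proportional. However,
by Mirzakhani and Petri \cite{mp}, geodesics of bounded length persist in the
limit. We will see that each of them changes the metric by a definite amount.

Our method has two parts. We first solve the K\"ahler-Einstein equation for one
isolated geodesic. The complex Hessian of its length is diagonal in the Fourier
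modes of the annular cover, so the Monge-Amp\`ere determinant is an infinite
product which can be evaluated. As in the Calabi ansatz, what remains is an
ordinary differential equation. We then add the solutions over all geodesics,
in the manner of McMullen, and compare the sum with the true metric. The sum is
known to be positive only on part of $\M_g$, so we cannot compare by a global
maximum principle. We use instead two integral inequalities whose constants do
not depend on the dimension.

We now fix the notation needed for the statements. Let $n=3g-3$. We normalize
the two metrics by $\Ric(\omega_{KE})=-\omega_{KE}$ and
$[\omega_{WP}]=\pi^2\kappa_1$, and we put
\[
\omega_0=\frac{13}{6\pi}\,\omega_{WP}.
\]
Let $P_g$ and $Q_g$ be the probability measures on $\M_g$ proportional to
$\omega_{WP}^n$ and $\omega_{KE}^n$. If a real $(1,1)$ form $\alpha$ has
eigenvalues $\mu_j$ with respect to a metric $\omega$, we write
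$|\alpha|_\omega=(\sum\mu_j^2)^{1/2}$. The letter $\gamma$ always denotes a
primitive unoriented closed geodesic, simple or not, and $\ell_\gamma$ is its
length. Finally, $\eta$ is the Dedekind function, and
\[
\rho=\frac{\ell}{2\pi},\qquad
S(m)=\frac{\sinh^2(\pi\sqrt m)}{m},\qquad
\cc=\exp\int_{-1/13}^0S(m)\,dm .
\]
The function $S$ is entire, and it is positive for $m>-1$. Our first result,
proved in Section 4, defines the correction term.

\begin{theorem}\label{ode}
There is a unique smooth function $U(\ell)$ on $(0,\infty)$ for which
$m=\rho^2(1+\frac{12}{13}U')$ is greater than $-1$ and
\begin{equation}\label{model}
S(m)\frac{dm}{d\ell}=\frac{\eta(i\rho)^2}{2\ell}\,e^{U+13\ell/12},\qquad
\lim_{\ell\to0}m=-\frac1{13},\qquad \lim_{\ell\to\infty}U=0.
\end{equation}
This function is nonnegative. As $\ell\to\infty$, each of $U,U',U''$ is
$O(e^{-\ell}\ell^{-13/6})$. As $\ell\to0$, we have $m+\frac1{13}\asymp\ell$ and
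$dm/d\ell\asymp1$.
\end{theorem}

With this function we form the series
\begin{equation}\label{omegaU}
\omega_U=\frac{13}{6\pi}\,\omega_{WP}+\sum_\gamma\ddb\,U(\ell_\gamma),
\end{equation}
which converges absolutely at every point of $\M_g$. The following is the main
theorem of the paper.

\begin{theorem}\label{main}
For every $\eps>0$, the set of points of $\M_g$ at which
\[
|\omega_{KE}-\omega_U|_{\omega_{KE}}<\eps
\]
has measure tending to $1$ as $g\to\infty$, both for $P_g$ and for $Q_g$. In
particular, on this set
$(1-\eps)\omega_{KE}\le\omega_U\le(1+\eps)\omega_{KE}$.
\end{theorem}

Note that $\omega_{KE}$ itself has norm $\sqrt{3g-3}$. Thus, on almost all of
the moduli space, the equivalence in \cite{lsy1} between $\omega_{KE}$ and a
metric of McMullen's type becomes an asymptotic equality. The next result
describes the metric in terms of the length spectrum.

\begin{theorem}\label{eigen}
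Consider the eigenvalues of $\omega_{KE}$ with respect to $\omega_0$ at
$X\in\M_g$, and the list of numbers
\[
\frac{dm}{d(\rho^2)}(\ell_\gamma),\qquad
\frac{k^2+m(\ell_\gamma)}{k^2+\rho(\ell_\gamma)^2}\quad(k=\pm1,\pm2,\dots),
\]
where $\gamma$ runs over the geodesics of $X$. After adjoining infinitely many
ones to each list, the two lists can be matched so that the sum of the squares
of the differences tends to $0$ in probability, for $P_g$ and for $Q_g$.
\end{theorem}

Our last result describes a surface chosen at random from the K\"ahler-Einstein
volume. Let $Z_X(s)$ be the Selberg zeta function of $X$.

\begin{theorem}\label{measure}
For Borel sets $A_g\subset\M_g$ we have $P_g(A_g)\to0$ if and only if
$Q_g(A_g)\to0$. Moreover
\[
\frac{dQ_g}{dP_g}(X)=\frac{1+o(1)}{\cc}\,Z_X(2)\prod_\gamma e^{U(\ell_\gamma)},
\]
where $o(1)$ tends to $0$ in probability. Under $Q_g$ the lengths $\ell_\gamma$
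converge in law to the Poisson process with intensity $S(m(\ell))\,dm(\ell)$.
\end{theorem}

Every statement which holds with probability tending to one for Weil-Petersson
random surfaces therefore holds for K\"ahler-Einstein random surfaces. The
spectral gap $\frac14-\eps$ of Anantharaman and Monk \cite{am1,am2} is an
example. The two models still differ: the limiting probability of a geodesic
shorter than $\eps$ is of order $\eps$ for $Q_g$ and of order $\eps^2$ for
$P_g$.

These results are asymptotic. We do not describe $\omega_{KE}$ on the
exceptional set, and we make no claim about its curvature tensor.

The sections are arranged as follows. Section 2 recalls the known results which
we use and gives three a priori estimates for $\omega_{KE}$. In Section 3 we
study the Hessians of the length functions, and in Section 4 we solve
\eqref{model}. Section 5 constructs an approximate K\"ahler-Einstein metric.
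Theorems \ref{main}, \ref{eigen} and \ref{measure} are proved in Section 6. The
appendix contains a computation of intersection numbers.

\section{The Weil-Petersson metric and the K\"ahler-Einstein metric}

In this section we write down the K\"ahler-Einstein equation and collect the
estimates which hold before any approximation is made. All surfaces have
curvature $-1$. We treat $\M_g$ as an orbifold; integrations by parts may be
carried out on a finite manifold cover. Constants are independent of $g$ unless
we say otherwise.

A tangent vector at $X$ is a harmonic Beltrami differential $B$, with
$\|B\|^2=\int_X|B|^2dA$. If $h_{j\bar k}$ is the matrix of this Hermitian form,
then $\omega_{WP}=\frac i2\sum h_{j\bar k}\,ds_j\wedge d\bar s_k$. We identify
$i\sum a_{j\bar k}\,ds_j\wedge d\bar s_k$ with the Hermitian form $a$. Thus
$\omega_0(B)=\frac{13}{12\pi}\|B\|^2$.

The canonical bundle of $\M_g$ is the determinant of the bundle of holomorphic
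quadratic differentials. The local index theorem for this bundle
\cite{zt,tz} states that
\begin{equation}\label{ricci}
-\Ric(\omega_{WP})=\omega_0+\ddb f,\qquad
f=-\log Z_X(2)=\sum_\gamma f_0(\ell_\gamma).
\end{equation}
Here $f$ is smooth, and
\[
f_0(\ell)=-2\sum_{k\ge2}\log(1-e^{-k\ell})>0.
\]
Put $\varphi=\log(\omega_{KE}^n/\omega_0^n)$ and $u=\varphi+f$. By
\eqref{ricci}, the K\"ahler-Einstein equation is
\begin{equation}\label{ma}
\omega_{KE}=\omega_0+\ddb u,\qquad \omega_{KE}^n=e^{u-f}\omega_0^n .
\end{equation}
We denote by $\nu$ the measure $e^\varphi P_g$, which is a multiple of $Q_g$.

\begin{lemma}\label{positive}
We have $u>0$ on $\M_g$.
\end{lemma}

{\bf Proof.} Let $t_j$ be the pinching coordinates at a boundary point. By
Theorems 1.1 and 1.4 of \cite{lsy1}, the density of $\omega_{KE}^n$ there is
comparable to
\begin{equation}\label{poincare}
\prod_j|t_j|^{-2}\bigl|\log|t_j|\bigr|^{-2},
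\end{equation}
with constants depending on $g$. By Corollary 4.1 of the same paper, the
density of $\omega_0^n$ is at most a multiple of
$\prod_j|t_j|^{-2}|\log|t_j||^{-3}$. So $\varphi$, and hence $u$, tends to
$+\infty$ at the boundary. At a minimum of $u$ we have
$\omega_{KE}\ge\omega_0$, and then \eqref{ma} gives $u\ge f>0$. \qed

\begin{lemma}\label{schwarz}
There is an absolute constant $C$ such that
$|\pa\log\ell_\gamma|_{\omega_{KE}}\le C$ for every $\gamma$.
\end{lemma}

{\bf Proof.} Fix a point $Y$ of the Teichm\"uller space. Let $z(X)$ be the
complex length of $\gamma$ in the quasi-Fuchsian group which uniformizes $X$
and $\overline Y$. It is holomorphic in $X$ and antiholomorphic in $Y$, it has
positive real part, and it equals $\ell_\gamma$ on the diagonal. Hence
$\pa\ell_\gamma=dz$ at $X=Y$. Yau's Schwarz lemma \cite{yau} says that a
holomorphic map from a complete K\"ahler manifold with Ricci curvature at least
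$-1$ to the hyperbolic plane does not increase distances. Applied to $z$, it
gives $|dz|\le C\operatorname{Re}z$. \qed

\begin{lemma}\label{volume}
We have $\limsup_{g\to\infty}\nu(\M_g)\le\cc$.
\end{lemma}

The proof is given in the appendix.

We also need some known facts about random surfaces. Let
$\ell_1\le\ell_2\le\cdots$ be the lengths $\ell_\gamma$ in increasing order,
and let $\ell_{ns}$ be the least length of a non-simple geodesic. Put
\[
\Lambda(\ell)=\frac{\cosh\ell-1}{\ell}=S(\rho^2)\frac{d(\rho^2)}{d\ell}.
\]

\begin{theorem}\label{random}
Under $P_g$ the following hold as $g\to\infty$.
\begin{enumerate}
\item The lengths $\ell_j$ converge in law to the Poisson process on
$[0,\infty)$ with intensity $\Lambda\,d\ell$.
\item $\ell_{ns}\to\infty$ in probability.
\item For all large $g$ and all $T\ge1$, the expected number of $\gamma$ with
$\ell_\gamma\le T$ is at most $Ce^T/T$.
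\end{enumerate}
\end{theorem}

The first two statements are due to Mirzakhani and Petri \cite{mp}. The third
combines two results. For $T\le12\log g$ the expectation is at most
$\int_0^T\Lambda+C_\beta e^{(1+\beta)T}/g$ for any $\beta>0$, and we take
$\beta=1/24$. This estimate goes back to Wu and Xue \cite{wx1}, and it is the
leading order of the expansion for all geodesics in \cite{am1}. For
$T>12\log g$ the expectation is $(\frac12+o(1))\operatorname{Li}(e^T)$ by
\cite[Theorem 3]{wx2}.

It follows from (3) that, for large $g$,
\begin{equation}\label{tail}
\int Y\,dP_g\le C,\qquad\text{where}\quad
Y=\sum_\gamma e^{-\ell_\gamma}(1+\ell_\gamma)^{-1/12}.
\end{equation}

\section{The geodesic length functions and their Hessians}

In this section we find the eigenvalues of a form
$\omega_0+\sum_\gamma\ddb F(\ell_\gamma)$ when the geodesics in the sum are far
from each other.

Let $\gamma$ have length $\ell$. Its annular cover $A_\gamma$ is the quotient
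of the strip $\{z=s+i\theta:|\theta|<\pi/2\}$ by $z\mapsto z+\ell$, with metric
$|dz|^2/\cos^2\theta$. For $k\in\mathbb Z$ put $p_k=k/\rho$ and
\[
e_k=N_k^{-1/2}\cos^2\theta\ \overline{e^{ip_kz}},\qquad
N_k=\frac{\ell\sinh\pi p_k}{2p_k(1+p_k^2)},\qquad N_0=\frac{\pi\ell}2 .
\]
The $e_k$ form an orthonormal basis of the square integrable harmonic Beltrami
differentials on $A_\gamma$. The lift of a tangent vector $B$ has a Fourier
expansion $B=\sum_kc_k(B)e_k$. Wolpert \cite{wol2} observed that this expansion
diagonalizes the complex Hessian. We need the exact coefficients, and we derive
them from a formula of Wolf.

\begin{lemma}\label{fourier}
We have
\[
|\pa\ell_\gamma(B)|^2=\frac{\ell}{2\pi}|c_0(B)|^2,\qquad
\ddb\ell_\gamma(B)=\frac1\pi\sum_{k\in\mathbb Z}\frac{|c_k(B)|^2}{1+p_k^2}.
\]
\end{lemma}

{\bf Proof.} The first variation is
$\pa\ell_\gamma(B)=\frac12\int_\gamma B\,ds$, which gives the first formula.
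The Weil-Petersson Hessian is given by \cite[Theorem 1.1]{wolf}. Adding its
values on $B$ and $iB$ and dividing by $4$, we get
\[
\ddb\ell_\gamma(B)=\int_\gamma(2-\Delta)^{-1}|B|^2\,ds
+\frac14\int_\gamma\overline B\,(1-\pa_s^2)^{-1}B\,ds .
\]
The function $G=\frac2\pi\bigl(1-(\frac\pi2-|\theta|)\tan|\theta|\bigr)$ is
positive, is $O(\cos^2\theta)$, and satisfies $(2-\Delta)G=2\delta_\gamma$ on
$A_\gamma$. Therefore $\int G\,dA=\ell$, and
\begin{equation}\label{wolf}
\ddb\ell_\gamma(B)=\frac12\int_{A_\gamma}G|B|^2dA
+\frac14\int_\gamma\overline B\,(1-\pa_s^2)^{-1}B\,ds .
\end{equation}
Both terms are diagonal in the Fourier modes. An elementary integration gives
\[
\int_{-\pi/2}^{\pi/2}G\,e^{-2p\theta}\cos^2\theta\,d\theta
=\frac{\sinh\pi p}{\pi p(1+p^2)^2}-\frac1{2(1+p^2)} .
\]
So the value of \eqref{wolf} on $e_k$ is
\[
\frac{\ell}{N_k}\cdot\frac{\sinh\pi p_k}{2\pi p_k(1+p_k^2)^2}
=\frac1{\pi(1+p_k^2)} .
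\]
This proves the second formula. \qed

\medskip
Let $B_1,\dots,B_n$ be an orthonormal basis of the tangent space at
$X=\mathbb H/\Gamma$, and let $K_X(x,y)=\sum_jB_j(x)\overline{B_j(y)}$. It is
classical that $K_X$ is the Poincar\'e series over $\Gamma$ of the reproducing
kernel of $\mathbb H$, whose absolute value is
$\frac3{4\pi}\cosh^{-4}(d(x,y)/2)$. The sum over the cyclic subgroup of
$\gamma$ is the kernel $K_\gamma(x,y)=\sum_ke_k(x)\overline{e_k(y)}$ of the
annulus.

If $\ell_1\ge\eps$, a ball of radius $D$ contains at most $C(\eps)e^D$ points
of an orbit. The terms of the Poincar\'e series at distance at least $D$
therefore have total size at most $C(\eps)e^{-D}$. In particular
$|K_X|\le C(\eps)$.

\begin{lemma}\label{crude}
If $\ell_1\ge\eps$, then $|\pa\log\ell_\gamma|_{\omega_0}\le C(\eps)$. For any
smooth $F$, the trace norm of $\ddb F(\ell_\gamma)$ with respect to $\omega_0$
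is at most
$C(\eps)(\ell_\gamma|F'(\ell_\gamma)|+\ell_\gamma^2|F''(\ell_\gamma)|)$.
\end{lemma}

{\bf Proof.} Sum $|\pa\ell_\gamma(B_j)|^2$ and formula \eqref{wolf} over the
basis, and use $|K_X|\le C(\eps)$. The two sums are at most
$C(\eps)\ell_\gamma^2$ and $C(\eps)\ell_\gamma$. Both forms are nonnegative, so
these traces are also their trace norms. \qed

\medskip
Together with Theorem \ref{ode} and the prime geodesic theorem, this lemma
gives the convergence of \eqref{omegaU}.

\begin{definition}
For a smooth function $F$ on $(0,\infty)$ let
\[
a_0[F]=1+\frac{12}{13}\Bigl(F'+\frac\ell2F''\Bigr),\qquad
a_k[F]=1+\frac{12}{13}\,\frac{F'}{1+p_k^2}\quad(k\neq0),
\]
and let $J[F]=\prod_{k\in\mathbb Z}a_k[F]$.
\end{definition}

Put $m_F=\rho^2(1+\frac{12}{13}F')$ and $M(m)=\int_0^mS$. Then
\begin{equation}\label{ak}
a_0[F]=\frac{dm_F}{d(\rho^2)},\qquad a_k[F]=\frac{k^2+m_F}{k^2+\rho^2}.
\end{equation}
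Euler's product for $\sinh$ gives $J[F]=a_0[F]\,S(m_F)/S(\rho^2)$, that is,
\begin{equation}\label{euler}
J[F]\,\Lambda=\frac{d}{d\ell}M(m_F).
\end{equation}

Let $\theta_{\gamma,k}$ be the tangent vector which represents the functional
$c_k$ of $\gamma$. By Lemma \ref{fourier}, the endomorphism which corresponds
to $\sum_\gamma\ddb F(\ell_\gamma)$ under $\omega_0$ is
\begin{equation}\label{endo}
A=\sum_\gamma\sum_k\bigl(a_k[F](\ell_\gamma)-1\bigr)\,
\theta_{\gamma,k}\otimes\theta_{\gamma,k}^* .
\end{equation}
We now show that the vectors in this formula are almost orthonormal.

\begin{lemma}\label{local}
Fix $L,\eps,N$ and a smooth $F$ which vanishes on $[L,\infty)$. Suppose that
$X$ satisfies
\begin{equation}\label{good}
\ell_1\ge\eps,\qquad \ell_{N+1}\ge L,\qquad \ell_{ns}\ge R.
\end{equation}
Embed the tangent space in an infinite dimensional Hilbert space and extend $A$
by zero. Then there are orthonormal vectors $v_{\gamma,k}$, for $\ell_\gamma<L$
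and $k\in\mathbb Z$, such that $\|v_{\gamma,0}-\theta_{\gamma,0}\|=o_R(1)$ and
\[
A-\sum_{\gamma,k}\bigl(a_k[F](\ell_\gamma)-1\bigr)\,
v_{\gamma,k}\otimes v_{\gamma,k}^*
\]
has trace norm $o_R(1)$. Here $o_R(1)\to0$ as $R\to\infty$, uniformly in $g$
and $X$.
\end{lemma}

{\bf Proof.} We first show that distinct lifts of the geodesics shorter than
$L$ are far apart. Let $a,b\in\Gamma$ have translation lengths less than $L$
and distinct axes at distance $d$. They generate a free group of rank two,
whose quotient is a pair of pants or a one-holed torus. The element $a^2b^2$ is
not a proper power in this group, and its homology class is neither zero nor
primitive. Its geodesic therefore crosses itself, and so does the image of this
geodesic in $X$. The translation length of $a^2b^2$ is at most $4L+2d$. Hence
$d\ge(R-4L)/2$.

By the estimate for the tail of the Poincar\'e series, $K_X-K_\gamma=o_R(1)$
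within any fixed distance of the core of $A_\gamma$. For the same reason
$K_X=o_R(1)$ on $\gamma\times\gamma'$ when $\gamma\ne\gamma'$. The inner
products of the $\theta_{\gamma,k}$ are normalized Fourier coefficients of
$K_X$ on the tori $\gamma\times\gamma'$. So for each fixed $k_0$, the Gram
matrix of the vectors with $|k|\le k_0$ is $I+o_R(1)$.

Next we sum \eqref{wolf} over the basis $B_j$. The result is an integral of
$K_X$ against a finite measure. Since $K_X$ is bounded, we may replace it by
$K_\gamma$ with an error $o_R(1)$. By Lemma \ref{fourier} and its proof, this
says that
\[
\sum_k\frac{\|\theta_{\gamma,k}\|^2}{1+p_k^2}=\sum_k\frac1{1+p_k^2}+o_R(1).
\]
Subtract the terms with $|k|\le k_0$ from both sides. We see that the terms of
\eqref{endo} with $|k|>k_0$ have total trace norm at most $C/k_0+o_R(1)$, where
$C$ depends only on the fixed data.

Now define $v_{\gamma,k}$ for $|k|\le k_0$ by orthonormalizing the
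$\theta_{\gamma,k}$, and complete these to an orthonormal family in any way.
The operator in the statement has trace norm at most $C/k_0+o_R(1)$. The lemma
follows by letting $k_0$ tend to infinity slowly with $R$. \qed

\section{The model equation and its asymptotics}

In view of Lemma \ref{local}, a sum $\sum_\gamma U(\ell_\gamma)$ will nearly
solve \eqref{ma} if
\begin{equation}\label{JU}
J[U]=e^{U-f_0}.
\end{equation}
By \eqref{euler}, this is the first order system
\begin{equation}\label{system}
U'=\frac{13}{12}\Bigl(\frac m{\rho^2}-1\Bigr),\qquad
M(m)'=e^{U-f_0}\Lambda .
\end{equation}
Since $\Lambda=e^\ell(1-e^{-\ell})^2/2\ell$ and
$\eta(i\rho)=e^{-\ell/24}\prod_{k\ge1}(1-e^{-k\ell})$, it is the differential
equation in \eqref{model}. We solve it on finite intervals and pass to the
limit.

\medskip
{\bf Proof of Theorem \ref{ode}.} Let $0<a<1<b$. Consider the solutions of
\eqref{system} with $m(a)=-1/13$. Since $m$ increases, $U'$ is bounded below on
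$[a,b]$, independently of $U(a)$. Consider the set of values $U(a)$ for which
the solution exists on $[a,b]$ and has $U(b)<0$. It is open, it contains all
sufficiently negative numbers, and it is bounded above. For these solutions $U$
is uniformly bounded above, and hence so is $m$. At the supremum of the set we
therefore obtain a solution on $[a,b]$ with $U(b)=0$. By \eqref{ak}, all of its
$a_k[U]$ are positive.

We claim that $U\ge0$. A negative minimum cannot occur at $b$, nor at $a$,
where $U'<0$. At an interior minimum we have $J[U]\ge1$, so $U\ge f_0>0$. This
proves the claim.

It follows that $U'(b)\le0$, that is, $m(b)\le\rho(b)^2$. Integration of
\eqref{system} then gives
$\int_a^be^{U-f_0}\Lambda\le\log\cc+\int_0^b\Lambda$. Since
$(1-e^{-f_0})\Lambda$ is integrable on $(0,\infty)$, we get
\[
\int_a^b(e^U-1)e^{-f_0}\Lambda\,d\ell\le C
\]
with $C$ independent of $a$ and $b$. This bounds $m$ on bounded intervals.
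Together with the lower bound for $U'$, it also bounds $U$ on compact subsets
of $(0,\infty)$.

We need two more uniform estimates, one at each end. For large $\ell$ we use
$\log a_k\le a_k-1$ and $\sum_k(1+p_k^2)^{-1}=\frac\ell2\coth\frac\ell2$. These
give
\[
U-f_0\le\mathcal LU,\qquad\text{where}\quad
\mathcal LF=\frac{6\ell}{13}\Bigl(F''+\coth\frac\ell2\;F'\Bigr).
\]
A direct computation shows that
\[
\mathcal L(e^{-\ell}\ell^{-\alpha})
=\Bigl(\frac{6\alpha}{13}+O(\ell^{-1})\Bigr)e^{-\ell}\ell^{-\alpha}.
\]
So $W=e^{-\ell}(\ell^{-13/6}-\ell^{-8/3})$ satisfies
\[
(\mathcal L-1)W=-\Bigl(\frac3{13}+o(1)\Bigr)e^{-\ell}\ell^{-8/3}\le-f_0
\]
for $\ell$ larger than a fixed $\ell_0>1$. By the maximum principle $U\le CW$
on $[\ell_0,b]$, with $C$ independent of $a$ and $b$.

For small $\ell$ we introduce
\[
\xi=-\frac{4\pi^2}\ell,\qquad \Phi=U+\frac{13\ell}{12}+\frac\xi{12},\qquad
p=\frac{d\Phi}{d\xi}=\frac{13m+1}{12}\ge0 .
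\]
The transformation law $\eta(i/\rho)=\sqrt\rho\,\eta(i\rho)$ turns
\eqref{model} into
\[
S(m)\frac{dm}{d\xi}=\frac{e^\Phi}{4\pi}\prod_{k\ge1}(1-e^{k\xi})^2 .
\]
For $\ell\le1$, both $S(m)$ and the product lie between positive constants. So
in this range
\begin{equation}\label{cusp}
\frac{dp}{d\xi}\asymp e^\Phi,\qquad
\frac{d(p^2)}{d\xi}\asymp\frac{d(e^\Phi)}{d\xi}.
\end{equation}
Since $p=0$ at $\ell=a$, we obtain $p^2\le Ce^\Phi$ on $[a,1]$.

Now let $a\to0$ and $b\to\infty$. A subsequence converges to a solution $U\ge0$
of \eqref{system} on $(0,\infty)$ which satisfies both estimates. By
\eqref{cusp}, the nondecreasing function $e^\Phi$ is integrable near
$\xi=-\infty$. It therefore tends to $0$, and so does $p$. Thus $m\to-1/13$.
Integrating \eqref{cusp} from $-\infty$ we get $p^2\asymp e^\Phi$, and so
$dp/d\xi\asymp p^2$. Hence $p\asymp|\xi|^{-1}\asymp\ell$ and
$dp/d\ell\asymp1$. These are the assertions at $\ell=0$.

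At infinity we know that $U=O(e^{-\ell}\ell^{-13/6})$. The function
$\sigma=M(m)-M(\rho^2)$ has derivative
$(e^{U-f_0}-1)\Lambda=O(\ell^{-19/6})$, so it has a finite limit. Since $S$
tends to infinity, $m-\rho^2\to0$. Since $(\log S)'(m)=O(m^{-1/2})$, we have
\[
\frac{S(m)}{S(\rho^2)}=1+O(\ell|U'|),\qquad
U'=\Bigl(\frac{13}{12}+o(1)\Bigr)\frac{\sigma}{\sinh^2(\ell/2)} .
\]
If the limit of $\sigma$ were not zero, we would have $|U|\asymp e^{-\ell}$. So
$\sigma=O(\ell^{-13/6})$, which gives the bound for $U'$. The bound for $U''$
follows from $a_0[U]=e^{U-f_0}S(\rho^2)/S(m)$.

Finally, let $U_1$ and $U_2$ be two solutions of \eqref{model} with $U_1>U_2$
somewhere. Their difference tends to $0$ at infinity, so at some point
$U_1>U_2$ and $m_1<m_2$. By \eqref{system} both inequalities persist as $\ell$
decreases, and $M(m_1)-M(m_2)$ becomes more negative. This contradicts the
condition at $\ell=0$. \qed

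\medskip
From now on we write $J=J[U]$. Since $\sigma\to0$, formula \eqref{euler} gives
\begin{equation}\label{mass}
\int_0^\infty(J-1)\Lambda\,d\ell=-M(-1/13)=\log\cc ,
\end{equation}
and the integral converges absolutely.

\section{The approximate K\"ahler-Einstein metric}

In this section we truncate the series \eqref{omegaU}. We also construct a
cut-off function on whose support the truncated series is a metric which nearly
solves \eqref{ma}.

Fix a smooth function $\zeta:\mathbb R\to[0,1]$ which is $1$ on $(-\infty,-1]$
and $0$ on $[0,\infty)$. Put
\[
U_L(\ell)=\zeta(\ell-L)U(\ell),\qquad J_L=J[U_L],\qquad
r_L=\log J_L-U_L+f_0 .
\]
By Theorem \ref{ode} and \eqref{ak}, there are constants $c_0,C>0$ such that,
for all large $L$ and all $k$ and $\ell$,
\begin{equation}\label{abounds}
c_0\le a_k[U_L]\le C(1+\ell^{-1}),\qquad \ell\,a_0[U_L]\ge c_0 .
\end{equation}
By \eqref{JU} and the decay of $U$ and its derivatives, we also have
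\begin{equation}\label{rL}
r_L=0\ \text{ for }\ell\le L-1,\qquad
|r_L|\le Ce^{-\ell}\ell^{-7/6}\ \text{ for }\ell\ge L-1 .
\end{equation}
By \eqref{euler}, formula \eqref{mass} holds for $J_L$ as well.

Given $L$, we define
\[
u_*=\sum_\gamma U_L(\ell_\gamma),\qquad \omega_*=\omega_0+\ddb u_* .
\]
Where $\omega_*$ is positive we put
\[
\varphi_*=\log(\omega_*^n/\omega_0^n),\qquad r=\varphi_*-u_*+f .
\]
Thus $r$ is the error in the K\"ahler-Einstein equation. Given also a function
$\chi:\M_g\to[0,1]$, we write
\[
\Omega=\{\chi>0\},\qquad E=\{0<\chi<1\},\qquad
\nu_*=1_\Omega\,e^{\varphi_*}P_g .
\]

\begin{prop}\label{cutoff}
For large $g$ one can choose $L=L(g)\to\infty$ and a Lipschitz function
$\chi=\chi_g$ with compact support, on which $\omega_*\ge\frac12c_0\omega_0$,
so that the following hold as $g\to\infty$.
\begin{enumerate}
\item $P_g(\chi=1)\to1$. On $\Omega$, the conclusion of Lemma \ref{local} holds
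for $F=U_L$ with errors tending uniformly to $0$, and
$\varphi_*-\sum_\gamma\log J_L(\ell_\gamma)$ tends uniformly to $0$.
\item $\limsup\nu_*(\Omega)\le\cc$.
\item $\int(e^{2|r|}-1)\,d\nu_*\to0$.
\item $\int_E(1+|\pa\chi|_{\omega_*}^8)\,d\nu_*\to0$.
\item $|\pa\chi|_{\omega_{KE}}\le C\,1_E$ almost everywhere.
\end{enumerate}
\end{prop}

{\bf Proof.} We use four parameters, chosen in this order: $L$ large, $\eps$
small, $N$ large and $R$ large. We assume that $\frac23\log N\ge L$. We will
show that, for any prescribed tolerance, the parameters can be chosen so that
(1)--(4) hold within that tolerance for all large $g$. The proposition then
follows by a diagonal argument.

Let $b_j=\eps$ for $j\le N$, and let $b_j=\frac23\log j$ for $j>N$. Define
\[
\tau=\min\Bigl\{\log\frac{\ell_{ns}}R,\ \inf_j\log\frac{\ell_j}{b_j}\Bigr\},
\qquad \chi=\min\{1,\max\{0,4\tau\}\}.
\]
For fixed $g$ we have $\ell_j\ge\log j-C(g)$ by \cite[Lemma 6.6.4]{buser} and
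the collar theorem. Since $\frac32>e^{1/4}$, only finitely many $j$ affect
$\chi$. So $\chi$ is Lipschitz, and at almost every point $d\chi$ is either $0$
or $4\,d\log\ell_\gamma$ for some $\gamma$. Lemma \ref{schwarz} now gives (5).

The conditions \eqref{good} hold on the support of $\chi$, which is therefore
compact. For large $R$, Lemma \ref{local} and \eqref{abounds} show that on this
support
\begin{equation}\label{det}
\omega_*\ge\tfrac12c_0\omega_0,\qquad
\varphi_*=\sum_{j\le N}\log J_L(\ell_j)+o_R(1).
\end{equation}
Together with Lemma \ref{fourier}, they also show that for $\ell_\gamma<L$
\begin{equation}\label{grad}
|\pa\log\ell_\gamma|^2_{\omega_*}
=\frac6{13\,\ell_\gamma\,a_0[U_L](\ell_\gamma)}+o_R(1)\le C .
\end{equation}
This constant does not depend on any of the parameters.

The set $\{\chi<1\}$ is contained in $E_1\cup E_2$, where
\[
E_1=\{\ell_1\le2\eps\},\qquad
E_2=\{\ell_{ns}\le2R\}\cup\{\ell_j\le0.9\log j\text{ for some }j>N\}.
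\]
If $\ell_j\le0.9\log j$, then $Y\ge j^{0.1}(1+\log j)^{-1/12}$. By \eqref{tail}
and Theorem \ref{random}(2), $\limsup_gP_g(E_2)$ tends to $0$ as $N\to\infty$,
uniformly in the other parameters. By Theorem \ref{random}(1),
$\limsup_gP_g(E_1)=O(\eps^2)$. With \eqref{det} this gives (1).

To estimate integrals against $\nu_*$, we use the change of measure for Poisson
processes. If the law of the process with intensity $\Lambda$ is multiplied by
$\prod_jJ_L(\ell_j)$, the result is $\exp\int(J_L-1)\Lambda=\cc$ times the law
of the process with intensity $J_L\Lambda$. Denote expectation for the latter
by $\mathbb E_L$. On the event $\{\ell_1\ge\eps,\ \ell_{N+1}\ge L\}$ the
product is bounded and involves only $j\le N$. By \eqref{det} and Theorem
\ref{random}(1) we therefore have
\begin{equation}\label{poisson}
\limsup_{g\to\infty}\int H(\ell_1,\dots,\ell_N)\,d\nu_*
\le(1+o_R(1))\,\cc\ \mathbb E_LH
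\end{equation}
for every bounded $H\ge0$ which is continuous almost everywhere. The choice
$H=1$ gives (2).

On $\Omega$ we have $f_0(\ell_j)\le Cj^{-4/3}$ for $j>N$. Hence
\[
|r|\le\sum_{j\le N}|r_L(\ell_j)|+CN^{-1/3}+o_R(1).
\]
By \eqref{rL},
\[
\mathbb E_L\exp\Bigl(2\sum_j|r_L(\ell_j)|\Bigr)
=\exp\int(e^{2|r_L|}-1)J_L\Lambda\,d\ell=1+O(L^{-7/6}).
\]
So (3) follows from \eqref{poisson}.

It remains to prove (4). On $E\setminus E_2$ we have $\ell_1\le2\eps$ and
$\chi=4\log(\ell_1/\eps)$, so $|\pa\chi|_{\omega_*}\le C$ by \eqref{grad}. By
\eqref{poisson}, the upper limit of the contribution of this set is at most
$C\int_0^{2\eps}J\Lambda=O(\eps)$.

On $E\cap E_2$ we use Lemma \ref{crude} and \eqref{det}, which give
$|\pa\chi|_{\omega_*}\le C(\eps)$. By the Schwarz inequality,
\[
\nu_*(E_2)^2\le P_g(E_2)\int e^{\varphi_*}\,d\nu_* .
\]
Apply \eqref{poisson} to
$H=1_{\{\ell_1\ge\eps\}}\prod_{j\le N}\max\{1,J_L(\ell_j)\}$. It shows that the
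upper limit of the last integral is bounded in terms of $\eps$ and $L$ alone.
So the contribution of $E\cap E_2$ is small when $N$ is large. This proves (4).
\qed

\section{The asymptotics of the K\"ahler-Einstein metric}

We now compare $\omega_{KE}$ with $\omega_*$, where $L$ and $\chi$ are as in
Proposition \ref{cutoff}. Until the end of the section, convergence in
probability refers to $P_g$. Let
\[
\varphi_U=\sum_\gamma\log J(\ell_\gamma)=\log Z_X(2)+\sum_\gamma U(\ell_\gamma).
\]

\begin{lemma}\label{contig}
The functions $u_*$ and $\varphi_U$ are bounded in probability, and
$\varphi_*-\varphi_U\to0$ in probability. The densities $d\nu_*/dP_g$ are
uniformly integrable, and $\nu_*(\Omega)\to\cc$. In particular,
$P_g(A_g)\to0$ if and only if $\nu_*(A_g)\to0$.
\end{lemma}

{\bf Proof.} By \eqref{tail}, the geodesics longer than $T$ contribute
uniformly little to $\varphi_U$ and to $\sum U(\ell_\gamma)$ when $T$ is large.
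By Theorem \ref{random}(1), these two sums therefore converge in law, jointly
with the lengths, to the same sums over the Poisson process. Since
$0\le u_*\le\sum U(\ell_\gamma)$, the first assertion follows.

We have $\log J_L-\log J=r_L+U_L-U$. So on $\Omega$ Proposition
\ref{cutoff}(1) and \eqref{rL} give
$|\varphi_*-\varphi_U|\le o(1)+CL^{-1}Y$, which tends to $0$ in probability.

Thus $d\nu_*/dP_g$ converges in law to a positive random variable, whose mean
is $\cc$ by \eqref{mass}. By Fatou's lemma and Proposition \ref{cutoff}(2), the
means converge as well. For nonnegative variables this implies uniform
integrability. The last assertion follows from uniform integrability in one
direction, and from the positivity of the limit in the other. \qed

\medskip
Let $w=u-u_*$, so that $\omega_{KE}=\omega_*+\ddb w$. Let $\mu_1,\dots,\mu_n$
be the eigenvalues of $\omega_{KE}$ with respect to $\omega_*$ on $\Omega$, and
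put
\[
D=\sum_j(\mu_j-1-\log\mu_j)\ge0 .
\]

\begin{prop}\label{compare}
Both $w$ and $D$ tend to $0$ in probability.
\end{prop}

{\bf Proof.} By \eqref{ma} and the definition of $r$, on $\Omega$ we have
\begin{equation}\label{ratio}
\sum_j\log\mu_j=\varphi-\varphi_*=w-r,\qquad d\nu=e^{w-r}d\nu_* .
\end{equation}
Write $\Delta_\omega w$ for the trace of $\ddb w$ with respect to $\omega$.
Then
\begin{equation}\label{laplace}
\Delta_{\omega_{KE}}w=\sum_j(1-\mu_j^{-1})\le w-r,\qquad
\Delta_{\omega_*}w=\sum_j(\mu_j-1)=w-r+D .
\end{equation}
Let $\omega$ be either of the two metrics, and let $\Theta$ be a nondecreasing
locally Lipschitz function. We integrate by parts and complete the square to
get
\begin{align}\label{cacc}
\begin{split}
\int\chi^2\Theta(w)\,\Delta_\omega w\ \omega^n
&=-\int\bigl(\chi^2\Theta'(w)|\pa w|^2_\omega
+2\chi\Theta(w)\operatorname{Re}\langle\pa\chi,\pa w\rangle_\omega\bigr)\omega^n\\
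&\le\int|\pa\chi|^2_\omega\,\frac{\Theta(w)^2}{\Theta'(w)}\ \omega^n ,
\end{split}
\end{align}
where $0/0$ is read as $0$. No constant here depends on $n$. We write $w_+$ and
$w_-$ for the positive and negative parts of $w$.

We first bound $w$ from below. Take $\omega=\omega_{KE}$ and $\Theta(w)=-w_-$.
By \eqref{laplace}, \eqref{cacc} and Proposition \ref{cutoff}(5),
\[
\int\chi^2w_-^2\,d\nu\le\int_\Omega\bigl(|r|w_-+C\,1_Ew_-^2\bigr)\,d\nu .
\]
The functions $w_-e^w$ and $w_-^2e^w$ are bounded. Hence \eqref{ratio} gives
\[
\int\chi^2w_-^2\,e^{w-r}\,d\nu_*\le C\int(|r|+1_E)\,e^{|r|}\,d\nu_* .
\]
The right side tends to $0$ by parts (3) and (4) of Proposition \ref{cutoff}.
By Lemma \ref{contig}, both $r$ and $w_-^2e^{-w_-}$ tend to $0$ in probability.
On the other hand, Lemma \ref{positive} gives $w_-\le u_*$, so $w_-$ is bounded
in probability. It follows that $w_-\to0$ in probability.

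Next take $\omega=\omega_*$ and $\Theta(w)=e^{w/2}$. By \eqref{laplace} and
\eqref{cacc},
\begin{equation}\label{upper}
\int\chi^2e^{w/2}(w_++D)\,d\nu_*\le\int w_-e^{w/2}\,d\nu_*
+\int\bigl(|r|+2|\pa\chi|^2_{\omega_*}\bigr)e^{w/2}\,d\nu_* .
\end{equation}
The first integrand on the right is bounded and tends to $0$ in probability, so
its integral tends to $0$. By the Schwarz inequality and \eqref{ratio}, the
square of the second integral is at most
\[
8\,\nu(\M_g)\int\bigl(r^2+|\pa\chi|^4_{\omega_*}\bigr)e^{|r|}\,d\nu_* .
\]
The factor $\nu(\M_g)$ is bounded by Lemma \ref{volume}. The integral tends to
$0$ by parts (2)--(4) of Proposition \ref{cutoff}: for its first term use
$r^2e^{|r|}\le2(e^{2|r|}-1)$, and for its second use the Schwarz inequality
again.

So the left side of \eqref{upper} tends to $0$. Since $w_-\to0$, we conclude
that $w_+$ and $D$ tend to $0$ in probability. \qed

\medskip
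We can now prove the theorems stated in the introduction.

\medskip
{\bf Proof of Theorem \ref{measure}.} By \eqref{ratio}, the total variation
norm of $\nu-\nu_*$ is
\[
2\int(1-e^{w-r})_+\,d\nu_*+\nu(\M_g)-\nu_*(\Omega).
\]
The integral tends to $0$ by Proposition \ref{compare}. By Lemmas \ref{volume}
and \ref{contig}, the upper limit of the remaining difference is at most $0$.
So $\nu-\nu_*\to0$ in total variation, and $\nu(\M_g)\to\cc$.

The first assertion now follows from Lemma \ref{contig}. The formula for the
density holds because
$\varphi-\varphi_U=(\varphi_*-\varphi_U)+w-r$ tends to $0$ in probability. By
uniform integrability, the law of the lengths under $Q_g$ converges to the
Poisson law with intensity $\Lambda$ multiplied by
$\cc^{-1}\prod_jJ(\ell_j)$. By \eqref{mass} and \eqref{euler}, this is the
Poisson law with intensity $J\Lambda\,d\ell=S(m)\,dm$. \qed

\medskip
In particular, convergence in probability has the same meaning for $P_g$ and
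$Q_g$.

\medskip
{\bf Proof of Theorem \ref{main}.} If $D$ is small, then every $\mu_j$ is close
to $1$ and $\sum(\mu_j-1)^2\le4D$. So $|\omega_{KE}-\omega_*|_{\omega_*}\to0$
in probability.

The function $U-U_L$ vanishes for $\ell\le L-1$. By Lemma \ref{crude} and
Theorem \ref{ode}, on the set $\{\ell_1\ge\eps\}$ the trace norm of
$\omega_U-\omega_*$ with respect to $\omega_0$ is at most
\[
C(\eps)\sum_{\ell_\gamma\ge L-1}e^{-\ell_\gamma}\ell_\gamma^{-1/6}
\le C(\eps)L^{-1/12}\,Y .
\]
Here $\eps>0$ is fixed and arbitrary, so this trace norm tends to $0$ in
probability. Since $\omega_*\ge\frac12c_0\omega_0$ on $\Omega$, the same holds
for $|\omega_U-\omega_*|_{\omega_*}$.

Finally, $\frac12\omega_*\le\omega_{KE}\le2\omega_*$ with probability tending
to $1$, so we may take both norms with respect to $\omega_{KE}$. The theorem
follows from the triangle inequality. \qed

\medskip
{\bf Proof of Theorem \ref{eigen}.} By Proposition \ref{cutoff}(1) and
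\eqref{abounds}, we have $\omega_*\le C(1+\ell_1^{-1})\omega_0$ on $\Omega$. So
$|\omega_{KE}-\omega_*|_{\omega_0}\to0$ in probability.

By Proposition \ref{cutoff}(1), the endomorphism of $\omega_{KE}-\omega_0$ is
therefore close, in the Hilbert-Schmidt norm, to a diagonal operator with
entries $a_k[U_L](\ell_\gamma)-1$. We may replace $U_L$ by $U$, since
\[
\sum_{\gamma,k}\bigl|a_k[U](\ell_\gamma)-a_k[U_L](\ell_\gamma)\bigr|
\le CL^{-1}Y .
\]
The theorem follows from \eqref{ak} and the Hoffman-Wielandt inequality. \qed

\section{Appendix: the proof of Lemma \ref{volume}}

Let $\lambda$ and $\delta$ be the Hodge class and the total boundary class of
the stack $\overline\M_g$. The logarithmic canonical class is
\[
13\lambda-\delta=\frac{13}{12}\Bigl(\kappa_1+\frac\delta{13}\Bigr),
\]
and it is ample \cite{ch}. The volume form $\omega_{KE}^n$ defines a metric on
the logarithmic canonical bundle. By \eqref{poincare}, its local
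plurisubharmonic weights are bounded above near the boundary. So
$\omega_{KE}/2\pi$ extends to a closed positive current in this class.

By \cite{bo}, the top power of the absolutely continuous part of a closed
positive current in a nef class has mass at most the top self-intersection of
the class. We apply this on a smooth finite cover of $\overline\M_g$
\cite{loo}. Since $\int\omega_{WP}^n=(\pi^2\kappa_1)^n$ by \cite{wol1}, we get
\begin{equation}\label{numbers}
\nu(\M_g)\le\frac{(\kappa_1+\delta/13)^n}{\kappa_1^n}
=\frac1{V_g}\int_{\overline\M_g}e^{2\pi^2\kappa_1+a\delta},\qquad
a=\frac{2\pi^2}{13}.
\end{equation}
Here and below
\[
V_{g,p}(b_1,\dots,b_p)=\int_{\overline\M_{g,p}}
\exp\Bigl(2\pi^2\kappa_1+\frac12\sum b_j^2\psi_j\Bigr)
\]
is the volume polynomial of Mirzakhani \cite{mi1}, $V_{g,p}$ is its value at
$0$, and $V_g=V_{g,0}$.

We use the following results of \cite{mi2} and \cite{mz}.
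\begin{enumerate}
\item The Taylor coefficients of $V_{g,p}(b)/V_{g,p}$ lie between $0$ and those
of $\prod_j\frac{\sinh(b_j/2)}{b_j/2}$. For fixed $p$ they converge to the
latter as $g\to\infty$.
\item For fixed $k$, $V_{g-k,2k}/V_g\to1$.
\item Let $x=2g-2+p$. For fixed $p$ we have
$V_{g,p}\asymp(4\pi^2)^x\,x!\,x^{-3/2}$. Since $V_{g-1,p+4}\le V_{g,p+2}$, the
upper bound holds uniformly in $p$.
\end{enumerate}

If $D_j$ are the local branches of the boundary, then
$e^{a\delta}=\prod_j(1+D_j\int_0^ae^{yD_j}dy)$. The normal bundle of the branch
belonging to a node $e$ has class $-\psi_e-\psi_e'$, and $\kappa_1$ restricts
to each stratum as the sum of the classes $\kappa_1$ of the factors. So the
integral in \eqref{numbers} equals
\begin{equation}\label{graphs}
\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{[0,a]^{E(\Gamma)}}
\prod_vV_{g_v,p_v}\bigl((i\sqrt{2y_e})_{e\ni v}\bigr)\prod_edy_e ,
\end{equation}
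where $\Gamma$ runs over the stable graphs of genus $g$.

By (1), the graphs with $k$ edges contribute at most $C^kV_gW_{g,k}$ in
absolute value, where
\[
W_{g,k}=\frac1{V_g}\sum_{|E(\Gamma)|=k}\frac1{|\Aut\Gamma|}\prod_vV_{g_v,p_v}.
\]
We claim that $W_{g,k}\le C^k(k!)^{-1/3}$, and that for fixed $k$ the graphs
with more than one vertex contribute $O(1/g)$ to $W_{g,k}$.

Let $k\ge1$. Label the vertices by $1,\dots,q$, where $q\le k+1$. Put
$x_j=2g_j-2+p_j$ and $x=\sum x_j=2g-2$. We count the pairings of the $2k$
half-edges, and we use (3) together with $\max x_j\ge x/q$. This gives
\begin{equation}\label{count}
W_{g,k}\le C^k\sum_q\frac1{q!}\sum_{(p_j)}\frac{(2k-1)!!}{\prod p_j!}
\sum_{(x_j)}\frac{\prod x_j!}{x!}.
\end{equation}
We have $x_j\ge s_j:=\max\{1,p_j-2\}$. Let $s=\sum s_j$. By concatenating
words, we see that multinomial coefficients satisfy
\[
\frac{\prod x_j!}{x!}\le\frac{\prod s_j!}{s!}\cdot
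\frac{\prod(x_j-s_j)!}{(x-s)!}.
\]
Since $\sum_j\binom dj^{-1}\le3$ for every $d$, induction on $q$ shows that the
last factor has sum at most $3^q$ over all $(x_j)$.

Also $s_j\le p_j$, $(2k-1)!!\le2^kk!$, and there are at most $4^k$ choices of
$(p_j)$. So \eqref{count} is at most $C^k$ times the largest value of
$k!/(q!\,s!)$. From $s\ge q$ and $s\ge2k-2q$ we get $q+s\ge4k/3$. Hence
\[
\frac{k!}{q!\,s!}\le\frac{2^{q+s}\,k!}{(q+s)!}\le C^k(k!)^{-1/3}.
\]
If $q\ge2$, the innermost sum in \eqref{count} is at most
$3^q\sum_{0<j<x}\binom xj^{-1}$, which is $O(1/g)$ for fixed $k$. This proves
the claim.

We may therefore divide \eqref{graphs} by $V_g$ and let $g\to\infty$ separately
for each $k$. Only the graph with one vertex and $k$ loops survives, and it has
$2^kk!$ automorphisms. By (1) and (2), its contribution tends to
\[
\frac1{k!}\Bigl(\frac12\int_0^a\frac{\sin^2\sqrt{y/2}}{y/2}\,dy\Bigr)^k
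=\frac1{k!}\Bigl(\int_{-1/13}^0S(m)\,dm\Bigr)^k .
\]
The sum of these limits over $k\ge0$ is $\cc$, and the lemma is proved. \qed

\end{document}
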